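# Markov's theorem for simple 2-dimensional braids and Alexander's theorem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two simple 2-dimensional braids have ambient isotopic closures in $R^4$ exactly when they are related by conjugations, stabilizations and their inverses. This answers a question of Kamada and shows that braid isotopy is unnecessary for simple braids. We also prove the piecewise linear Alexander theorem in every dimension.

## 1. Introduction

The theorems of Alexander and Markov reduce the classification of oriented links in $R^3$ to a problem about braid groups (cf. [A; B; Mo]). Kamada [K1; K2] obtained analogues for surfaces in $R^4$. He used Viro's 2-dimensional braids, which are close relatives of Rudolph's braided surfaces [R]. His Markov theorem passes through non-simple braids, and it needs braid isotopy in addition to conjugation and stabilization. Our main result removes both features.

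**Definition.** A *2-dimensional braid* of degree $m$ is a compact oriented surface $B\subset D_1^2\times D_2^2$ whose projection to $D_2^2$ is an orientation-preserving $m$-fold branched covering, and whose boundary is $X_m\times\partial D_2^2$ for a fixed set $X_m$ of $m$ points. It is *simple* if every fiber has at least $m-1$ points. We identify braids that differ by a fiber-preserving isotopy fixed over $\partial D_2^2$.

Capping $B$ with $m$ disks gives its *closure* $\widehat B\subset D_1^2\times S^2\subset R^4$. More generally, fix a line $\ell$ through the origin of $R^{n+2}$. A closed oriented $n$-manifold in $R^{n+2}\setminus\ell$ is a *closed braid* if the projection $R^{n+2}\setminus\ell\to S^n$ restricts to an orientation-preserving branched covering on it.

**Theorem 1.** *For every $n\ge1$, every closed oriented locally flat piecewise linear $n$-manifold in $R^{n+2}$ is ambient isotopic to a closed braid.*

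This was known for $n=1$ (Alexander [A]), $n=2$ (Viro, and Kamada [K3]) and $n=3$ (Kolay [Ko]).

Call a conjugate of $\sigma_1^{\pm1}$ in the braid group $\mathrm{Br}_m$ a *band*. A *braid system* is a sequence $\mathbf a=(a_1,\dots,a_k)$ of bands with product $1$. Consider three moves:

- (I) replace $(a_i,a_{i+1})$ by $(a_{i+1},a_{i+1}^{-1}a_ia_{i+1})$;
- (II) conjugate all the $a_i$ by one element of $\mathrm{Br}_m$;
- (III) replace $\mathbf a$ by the system $(\mathbf a,\sigma_m,\sigma_m^{-1})$ in $\mathrm{Br}_{m+1}$.

Monodromy identifies simple 2-dimensional braids with braid systems modulo (I). Under this identification (II) is *conjugation* and (III) is *stabilization* [K2].

**Theorem 2.** *For simple 2-dimensional braids $B$ and $B'$ the following are equivalent.*

1. *$\widehat B$ and $\widehat{B'}$ are ambient isotopic as oriented surfaces in $R^4$.*
2. *$B$ and $B'$ are related by conjugations, stabilizations and their inverses, through simple braids.*
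3. *$B$ and $B'$ can be turned into the same braid by conjugations and stabilizations alone.*

*Remark.* Kamada asked in [K1] whether (1) implies (2) when braid isotopies through simple braids are also allowed. Every closed oriented surface in $R^4$ is isotopic to the closure of a simple braid [K3]. So Theorem 2 identifies the isotopy classes of such surfaces with braid systems modulo (I)–(III). Simplicity is essential: Shimizu and Yaguchi [SY] show that braid isotopy cannot be omitted for general braids. A Markov-type theorem for families of singular surface braids, attributed to Kamada, is announced in [Ma]; we know of no published proof that stays among simple braids. We claim no Markov theorem above dimension four.

Theorem 1 is piecewise linear. For Theorem 2 we work smoothly, since smooth and locally flat piecewise linear surfaces in $R^4$ have the same isotopy classification.

## 2. Outline of the proof

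Let $\pi:R^{n+2}\to R^{n+1}=\ell^\perp$ be the orthogonal projection. As in [B; K1; Ko], an oriented simplex $[v_0,\dots,v_n]$ is *positive* or *negative* according to the sign of $\det(\pi v_0,\dots,\pi v_n)$. After a perturbation, a manifold $M$ as in Theorem 1 is a finite union of positive and negative simplices with disjoint interiors. If all are positive, $M$ is a closed braid [Ko, Theorem 3]. So Theorem 1 follows by induction from the next lemma.

**Lemma 1 (Sawtooth Lemma).** *Any one negative simplex of $M$ can be replaced by finitely many positive simplices without changing the ambient isotopy class.*

For Theorem 2, write points of $R^4=R^2\times\mathbb C$ as $(b,z)$ with $z=x+h\sqrt{-1}$. Put $p(b,z)=b$ and $\pi(b,z)=(b,x)$. Let $f:F\to R^4$ be an embedding of a closed oriented surface. A point $y$ is *visible from above* (or *below*) if the open ray from $f(y)$ in the direction $\partial_h$ (or $-\partial_h$) misses $f(F)$.

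**Definition.** The embedding $f$ is *admissible* if there is a finite set $\Sigma\subset F$ such that:

- near each point of $\Sigma$, the map $pf$ is smoothly equivalent to $\zeta\mapsto\zeta^2$, preserving orientations;
- $\pi f$ is an immersion on $F\setminus\Sigma$;
- every point of $N=\{y\in F\setminus\Sigma:\det d(pf)_y\le0\}$ is visible from above or from below.

An isotopy $f_t$ of admissible embeddings, with $\Sigma$ fixed, is *generic* if the following holds off $\Sigma$. In local coordinates depending smoothly on $t$, the map $pf_t$ is $(w,s)\mapsto(w,\psi)$, where $\psi$ is one of

$$s,\qquad s^2,\qquad s^3+ws,\qquad s^3+(\tau\pm w^2)s,\qquad s^4+\tau s^2+ws, \tag{2.1}$$

and $\tau$ is a local time coordinate. The lips, beaks and swallowtail points ($w=s=\tau=0$ in the last two forms) are the *events*. We require them to occur at distinct interior times. These are the singularities of a generic one-parameter family of maps between surfaces (cf. [Ri]). An embedding is *generic* if only the first three forms occur.

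The closure of a simple braid $B$ has a generic admissible *standard position*. Place $B$ over $D_2^2\subset R^2$ with $X_m$ real, and close it with $m$ nested disks in $\{h=0\}$. Each disk runs outward, folds once along a circle, and returns with $x$ smaller than anywhere on $B$. Then $N$ consists of $m$ disks, each projecting onto a disk that contains $D_2^2$.

Write $\sim$ for the equivalence relation generated by (I)–(III).

**Lemma 2.** *If $\widehat B$ and $\widehat{B'}$ are ambient isotopic then, after conjugations and stabilizations of $B$ and $B'$, their standard positions are joined by a generic admissible isotopy.*

**Lemma 3.** *One can assign a $\sim$-class $\Phi(f)$ to each generic admissible embedding $f$ so that:*

- *(a) the standard position of $\widehat B$ receives the class of $B$;*
- *(b) the two ends of a generic admissible isotopy receive the same class.*

We construct $\Phi$ by cutting $N$ into disks and throwing each across the axis. The device is Alexander's, and the use of both over and under throws follows [Mo; LR]. The new point is that this can be done in families with all branching of local degree at most three, where the resolution into simple branch points is unique.

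*Proof of Theorem 2.* Lemmas 2 and 3 give (1)⇒(2). Conjugation and stabilization preserve the isotopy class of the closure [K1], so (3)⇒(1).

Up to (I) and (II), the stabilizations of the conjugates of $\mathbf a$ have the following description:

(∗) They are the systems $(\mathbf a,\alpha,\alpha^{-1})$, where the old points lie in a disk $Q$, the new point lies outside $Q$, and $\alpha$ is the half twist along an arc that joins the new point to an old one and crosses $\partial Q$ once.

Given two such systems, put their new points on opposite sides of $Q$. The pairs $(\alpha,\alpha^{-1})$ and $(\alpha',\alpha'^{-1})$ can be exchanged by (I), so $(\mathbf a,\alpha,\alpha^{-1},\alpha',\alpha'^{-1})$ is a stabilization of both. This diamond property gives (2)⇒(3) by induction. ∎

## 3. Sawteeth

*Proof of Lemma 1.* For convex polytopes $D$ and $P$ put

$$\mathrm{Sh}(D,P)=\{\mu y'-(\mu-1)y:\ y\in D,\ y'\in P,\ \mu\ge1\}.$$

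This set is a linear image of a polyhedron, so it is closed. A point $c\notin D$ lies outside it exactly when all the segments $(y,c]$ with $y\in D$ miss $P$.

Let $A$ be the negative simplex and $P_1,\dots,P_k$ the others. Choose $k+1$ points $c_0,\dots,c_k$ on $\ell$, and further points separating consecutive ones. Each separating point spans with each $P_i$ a hyperplane transverse to $\ell$. Triangulate $A$ so that each $n$-simplex $D$ lies on one closed side of every such hyperplane.

Then $\mathrm{Sh}(D,P_i)$ contains at most one $c_j$. Indeed, suppose it contains two. Let $\phi$ be an affine function defining the hyperplane through $P_i$ and a separating point between them. Since
$$\phi(\mu y'-(\mu-1)y)=-(\mu-1)\phi(y),$$
the function $\phi$ takes both signs on $D$, a contradiction.

So for each $D$ some $c_D\in\ell$ lies outside all the sets $\mathrm{Sh}(D,P_i)$. These sets are closed, so we may take the $c_D$ distinct. The cone $c_D*D$ meets $M$ only in $D$. The vertices of $A$ and any two points of $\ell$ are affinely independent, so different cones meet only inside $A$.

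One at a time, move each $c_D$ to $c_D-\varepsilon\pi(y_D)$, where $y_D$ is the barycenter of $D$. The two properties just stated persist for small $\varepsilon>0$, because $\mathrm{Sh}(D,P)$ is closed when $P$ is a $P_i$ or another cone.

Now replace each $D$ by $c_D*\partial D$. This cellular move is realized by an ambient isotopy [RS1, 4.15]. The vector $\pi(c_D)$ is a combination of the projected vertices of $D$ with all coefficients negative. Substituting $c_D$ for a vertex therefore reverses the sign of the determinant, so every new simplex is positive. ∎

## 4. Admissible isotopies

We use the local compression theorem of Rourke and Sanderson, in its relative and parametrized form [RS2] (see also [Gr, 2.4.5]).

**Compression Theorem.** *Let $f_t$, $t\in I$, be embeddings of a compact surface $F^\circ$ in $R^3\times R$, with a continuous family of nowhere tangent vector fields. Suppose these equal $\partial_h$ near a closed set $K\supset\partial(F^\circ\times I)$. Then there is an arbitrarily $C^0$-close family of embeddings, agreeing with $f_t$ on $K$, to which $\partial_h$ is nowhere tangent.*

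*Proof of Lemma 2.*

**Step 1: matching the branch points.** Each component of a closure has equally many positive and negative branch points, since its own braid system has product $1$. After a conjugation we can stabilize any chosen component, which raises this number by one.

So we may take an isotopy $f_t$ between the standard positions, stationary near its ends, such that $f_0$ and $f_1$ have the same nonzero number of branch points of each sign on each component of $F$. We may assume that near each branch point they have the form

$$f(\zeta)=f(0)+(u\zeta^2,\zeta)\quad\text{or}\quad f(0)+(u\zeta^2,\bar\zeta),\tag{4.1}$$

according to its sign, with $u=1$.

The vector $\partial_h$ gives a section of the normal bundle over $F\times\partial I$. In (4.1), with the normal plane identified with the base plane, this section is $\mp2\sqrt{-1}\,u\zeta$. It vanishes exactly at the branch points, with index equal to the sign. Extend it generically over $F\times I$, with oriented zero set $Z$.

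Join the branch points of $f_0$ to those of $f_1$ of the same sign by disjoint arcs transverse to the levels. Every component contains such an arc, and an arc may be led around any loop. So we can choose their union $Z'$ with $[Z-Z']=0$ in $H_1(F\times I)$.

There is then a section $\nu$ with the same boundary values which vanishes, nondegenerately, exactly on $Z'$. To see this, choose it first near $Z'$. The obstruction to extending it is Poincaré dual to a combination of meridians of $Z'$, and twisting the section along $Z'$ removes it. Reparametrize so that $Z'=\Sigma\times I$ and the coordinates $\zeta$ at the two ends agree.

**Step 2: the model along $\Sigma$.** The Stiefel manifold $V_2(R^4)$ is simply connected. So an ambient isotopy relative to the ends, carrying $\nu$ along, makes $df_t$ independent of $t$ at each point of $\Sigma$.

The derivative of $\nu$ there is a loop of linear isomorphisms. It is homotopic to $\zeta\mapsto\mp2\sqrt{-1}\,u_t\zeta$ for some loop $u_t$ in the unit circle. A $C^1$-small change gives $f_t$ the form (4.1) with $u=u_t$ near that point. After a homotopy, $\nu=\partial_h$ near $\Sigma\times I$.

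Apply the Compression Theorem to the complement $F^\circ$ of small open disks about $\Sigma$, keeping a collar of $\partial(F^\circ\times I)$ fixed. A sufficiently small change does not reach the removed disks. Now $\pi f_t$ is an immersion off $\Sigma$.

**Step 3: hidden points.** Call a point *hidden* if it is visible from neither side. Hidden points form a closed subset of $(F\setminus\Sigma)\times I$. We seek vector fields $v_t$ on $R^3$, with $dx(v_t)=1$, that are positively transverse to $\pi f_t$ at every hidden point off $\Sigma$. Our convention is that $\partial_x$ is positively transverse where $\det d(pf_t)>0$. The requirement on $v_t$ is open and convex, so it suffices to meet it locally.

Near $t=0,1$ the field $\partial_x$ works. Elsewhere, put the family in general position, allowing the models (4.1) to be translated.

At most one other sheet then passes through a point of $\pi f_t(\Sigma)$. Locally this sheet lies entirely above or entirely below the model disk, so it contains no hidden point there. Hence $\partial_x$ also works near $\pi f_t(\Sigma)$.

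Away from these points, the $k$-fold points of the family form a set of dimension $4-k$. Over such a point, $k-2$ sheets are hidden if $k\ge3$, and none otherwise. Linear dependence of $dx$ and the conormals of $k-2$ given sheets has codimension $5-k$. By multijet transversality it does not occur. So some vector is positive on all these covectors, as required.

A partition of unity now gives $v_t$, equal to $\partial_x$ near $t=0,1$, near $\pi f_t(\Sigma)$, and outside a compact set. We straighten it by its flow, as in [RS2]. Define $\varphi_t(q)=(b,x(q))$, where $b$ is the base coordinate of the integral curve through $q$ when $x\ll0$.

The diffeomorphism $\varphi_t$ of $R^3$ takes $v_t$ to $\partial_x$, and is the identity for $t=0,1$. Near $\pi f_t(\Sigma)$ it is a diffeomorphism of the base times the identity in $x$. The map $\varphi_t\times\mathrm{id}$ preserves visibility, so $(\varphi_t\times\mathrm{id})f_t$ is admissible.

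Admissibility survives $C^1$-small perturbations fixed near $\Sigma$. A final perturbation therefore makes the isotopy generic. ∎

## 5. The braid of a division

Let $f$ be a member of a generic admissible isotopy, and identify $F$ with $f(F)$. Write $\deg y$ for the local degree of $p|F$ at $y$. It is at least $-1$, and is negative only on $N$. A *pair* is an ordered pair $(y,y')$ of points of $N$ with $p(y)=p(y')$ and $x(y)<x(y')$.

**Definition.** A *division* $\mathcal C$ consists of closed disks $C_1,\dots,C_m$, called *cells*, with distinct *labels* $(\epsilon_j,c_j)\in\{\pm1\}\times R$, such that:

- (D1) the cells have union $N$ and disjoint interiors, and their boundaries form a finite graph of smooth arcs;
- (D2) $C_j$ is visible from above if $\epsilon_j=1$, and from below if $\epsilon_j=-1$;
- (D3) if $(y,y')\in C_j\times C_k$ is a pair and $\epsilon_j=\epsilon_k$, then $c_j<c_k$.

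By (D2) and (D3), $p$ is injective on each cell. Put
$$d(y)=\deg y+\#\{j:y\in C_j\}\ \ge 0.$$
Only finitely many points have $d\ge2$.

A *deformation* is a family of divisions of embeddings $f_t$, for $t$ in a compact interval $J$, with fixed labels and with each $\bigcup_t C_{j,t}\times\{t\}$ compact. We carry out the next construction for a whole deformation at once. It also works if a cell is sometimes empty or a point.

**Tethers.** For large $H$ put $e_j=c_j+\epsilon_jH\sqrt{-1}$. The *tether* of $y\in C_j$ is the segment $(z(y),e_j]$ in the fiber over $p(y)$. We claim that tethers miss $F$, and that tethers of different cells are disjoint.

By compactness, visibility and the immersion condition, there is $\delta>0$ with the following property. If $y\in C_j$ and $y'\in F$ lie in one fiber, with coordinates $(x,h)$ and $(x',h')$, and $\epsilon_j(h'-h)>0$, then $|x'-x|>\delta|h'-h|$. Take $H$ so large that all tethers have $|dx/dh|<\delta/2$.

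Then tethers miss $F$, and tethers of opposite signs miss each other. Two tethers of the same sign from different points have the same left-to-right order at both ends of their common range of heights, by (D3). Two tethers from the same point have different ends. This proves the claim.

**Thrown sheets.** Put $S^2=R^2\cup\{\infty\}$ and $X=S^2\times J$. Let $A_j\subset X$ be the projection of the $j$-th cell. The coordinate $z$ defines a continuous function on $A_j$. Extend it to a continuous function $z_j$ on $X$, with values in a fixed rectangle containing every $z(f_t(F))$. Put
$$g_j=z_j+\lambda_j(e_j-z_j),$$
where $\lambda_j:X\to[0,1]$ is continuous and vanishes exactly on $A_j$. We require:

(†) Over each point of $X$, the segments $[g_j,e_j]$, with $g_j$ omitted over $A_j$, miss $F$ and are mutually disjoint.

To achieve this, let $T_j$ be the union of $X\times\{e_j\}$ and the tethers of the $j$-th cell. The $T_j$ are disjoint closed subsets of the complement of the surfaces in $X\times\mathbb C$. So they have disjoint open neighborhoods $U_j$ there. The supremum of those $\lambda\in(0,1]$ for which $z_j+\lambda(e_j-z_j)$ lies outside $U_j$ (taken to be $0$ if there are none) is upper semicontinuous, less than $1$, and zero on $A_j$. Choose $\lambda_j$ to exceed it off $A_j$.

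Increasing any $\lambda_j$ preserves (†), and the construction allows further parameters. Hence any two choices of $H$, $z_j$ and $\lambda_j$ are joined by a path of choices.

For $b\in S^2$ define the divisor
$$G_t(b)=\sum_{y\in F,\ p(y)=b}(\deg y)\,[z(y)]+\sum_j[g_j(b,t)].$$
Its multiplicity at $z(y)$ is $d(y)$, and its other multiplicities are at most $1$. It is therefore effective. It has degree $m$, and by additivity of local degrees it is continuous in $(b,t)$.

Suppose all cells are disks. The support of $G_t$ is obtained from $F$ by replacing each $C_j$ with the graph of $g_j$ over the disk $S^2\setminus\operatorname{int}p(C_j)$. It is thus a surface homeomorphic to $F$, and a branched covering of $S^2$. The Riemann–Hurwitz formula gives

$$\sum_{d(y)\ge2}(d(y)-1)=2m-\chi(F).\tag{5.1}$$

The points of $G$ near $y$, over a small circle about $p(y)$, form the *local braid* at $y$, of degree $d(y)$.

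**Lemma 4.** *If $d(y)\ge2$, the closure of the local braid at $y$ is the unknot.*

*Proof.* For $y\in\Sigma$ the differential of $z$ is invertible, so the local braid is $\sigma_1^{\pm1}$.

Let $y\in N$. Let $\Delta$ be a thin disk neighborhood, in the strip $|h|\le H$, of the union of $z(y)$ and its tethers. Let $E$ be a small round disk centered at $p(y)$, with boundary transverse to $p|F$. The link $L=F\cap(\partial E\times\Delta)$ lies in a neighborhood of $y$ in $F$ on which $\pi$ is injective. It has a diagram without crossings, so it is trivial in the 3-sphere $\partial(E\times\Delta)$.

By (2.1), the projection of a smooth arc issuing from $y$ is not flat at $y$, so it meets each small circle about $p(y)$ once. Hence each cell $C_j$ containing $y$ meets $L$ in a single arc. The closed local braid is obtained from $L$ by replacing these arcs with the graphs of the $g_j$ over the complementary arcs of $\partial E$.

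An old arc and its replacement together form the graph of $g_j$ over $\partial E$. This curve bounds a locally flat disk, made of the segments $[g_j,e_j]$ over $\partial E$ and the disk $E\times\{e_j\}$. By (†), these disks meet $L$ only in the old arcs and meet each other only at ends of those arcs. So the closed local braid is isotopic to $L$. It is connected because the support of $G$ is a surface. ∎

If $d\le2$ everywhere, Lemma 4 shows that each double point of $G$ contributes a band to the monodromy. Bands coming from one fiber commute. We obtain a braid system, whose class modulo (I) and (II) we denote by $[\mathcal C]$.

**Lemma 5.** *If $\beta\in\mathrm{Br}_3$ has unknotted closure, any two factorizations of $\beta$ into two bands are related by moves (I) and their inverses.*

*Proof.* Use the standard surjection $\mathrm{Br}_3\to SL_2(\mathbb Z)$, whose kernel is generated by $(\sigma_1\sigma_2)^6$. A band of sign $\epsilon$ maps to a transvection $T_v^\epsilon$ along a primitive vector $v$, and is determined by $\epsilon$ and $\pm v$.

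If $\beta$ maps to $T_v^\epsilon T_{v'}^{\epsilon'}$, the determinant of its closure is
$$|2-\operatorname{tr}(T_v^\epsilon T_{v'}^{\epsilon'})|=\det(v,v')^2.$$
This equals $1$, so each factorization is simultaneously conjugate to $(\sigma_1^\epsilon,\sigma_2^{\epsilon'})$.

After a move (I), two given factorizations have the same sequence of signs. They then differ by conjugation by some $\gamma$ commuting with $\beta$. The image of $\beta$ in $PSL_2(\mathbb Z)$ has order $3$ or is hyperbolic of trace $3$, and in both cases it generates its own centralizer. So $\gamma$ is a power of $\beta$ times a central element. Conjugating both factors by their product is the square of a move (I). ∎

**Lemma 6.** *Suppose that in a deformation all cells are disks, $d\le3$ always, and $d\le2$ except at finitely many times. Then $[\mathcal C_t]$ is the same at all the other times.*

*Proof.* Fix $t_0$. Take small disjoint disks $E$ about the base points over which $G_{t_0}$ has a multiple point. For $t$ near $t_0$ there are no multiple points outside these disks, so the monodromy there is constant.

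Over each $E$, the divisor $G_t$ splits into clusters lying in disjoint disks of $\mathbb C$, one for each point of $G_{t_0}$ over the center. The boundary braid of a cluster is the corresponding local braid at time $t_0$.

Let $t$ be a non-exceptional time. A cluster of degree $d$ has connected boundary, so it has at least $d-1$ double points. By (5.1) it has exactly $d-1$. For $d=2$ its band is determined. For $d=3$ its two bands are determined up to (I), by Lemmas 4 and 5. Bands of different clusters commute, and the lemma follows. ∎

In particular, $[\mathcal C]$ does not depend on $H$, $z_j$ or $\lambda_j$.

**Lemma 7.** *Consider a family of divisions with $d\le2$, in which $C_1,\dots,C_m$ are always disks, while $C_{m+1}$ is empty for $t<0$, a point $y$ for $t=0$, and a disk for $t>0$. Suppose that $d(y)=2$ at $t=0$, and that exactly two points near $y$ have $d=2$ for small $t>0$. Then the class for small $t>0$ is a stabilization of the class of $C_1,\dots,C_m$ for small $t<0$.*

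*Proof.* For $t\le0$ put $G'_t=G_t-[g_{m+1}]$. This is the divisor of the first $m$ cells. By (5.1) and the proof of Lemma 6, each double point of $G'_0$ persists as one double point of $G_t$ on both sides of $t=0$.

The remaining cluster, at $y$, has degree two. It has no double point for $t<0$, so its boundary braid is trivial. For $t>0$ it therefore contributes $(\alpha,\alpha^{-1})$. Here $\alpha$ is the half twist along the arc joining its two points inside a thin neighborhood of the new tether at $y$.

For $t<0$, increasing $\lambda_{m+1}$ to $1$ moves the last sheet to the constant sheet $e_{m+1}$ without collisions, by (†). It carries the arc to one running along the tether. There is a disk $Q$ whose interior contains all points of $G'_t$ and this arc, apart from its end $e_{m+1}\in\partial Q$. Pushing $e_{m+1}$ slightly out of $Q$ gives exactly the situation (∗). ∎

## 6. Changing the division

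Near a cusp, lips or beaks point, write $\psi=s^3+as$. The set $N$ is either $\{3s^2+a\le0\}$ or $\{3s^2+a\ge0\}$. Call the point *thin* in the first case and *thick* in the second. At a swallowtail, the symmetry $(w,s)\mapsto(-w,-s)$ lets us take $N=\{4s^3+2\tau s+w\ge0\}$, and we call this point thick too.

Near a point of $N$ that is not thick, $N$ meets each line $w=\text{const}$ in at most one interval, on which $\psi$ is strictly monotone. So no pair lies near such a point, even at nearby times.

Near a thick point the same holds on each side of the curve $s=s_0$, where
$$s_0=0\ \text{ for cubic }\psi,\qquad s_0=\sqrt{\max(0,-\tau)/6}\ \text{ for quartic }\psi.$$
Also $\partial x/\partial s\ne0$, because $\pi f$ is an immersion. So this curve separates the first members of nearby pairs from the second members. At a thick cusp all nearby pairs have $w<0$, and any arc entering $N$ from the cusp transversely to $\partial N$ separates them equally well.

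We say that the cells are *split* if exactly two cells $C^-,C^+$ contain each thick point, with first members of nearby pairs lying only in $C^-$ and second members only in $C^+$. For labelled cells we also require $c^-<c^+$ when the signs agree.

**Lemma 8.** *Let labelled cells vary with $t$, with compact traces, and remain split in fixed neighborhoods of the thick points at time $t_0$. If (D2) and (D3) hold at $t_0$, they hold for $t$ near $t_0$.*

*Proof.* Visibility from a given side is an open condition off $\Sigma$. Suppose that for a sequence $t\to t_0$ there are pairs in $C_j\times C_k$, where $\epsilon_j=\epsilon_k$. Pass to a limit $(y,y')$. If $y\ne y'$, then $x(y)\ne x(y')$ by visibility, so the limit is a pair and $c_j<c_k$. If $y=y'$, this point is thick, and splitting gives $c_j<c_k$. ∎

**Lemma 9.** *Let $K_+,K_-\subset N$ be compact sets, visible from above and from below respectively. Cut $N$ into split cells. Suppose the cells at thick points are sufficiently small, and the others are sufficiently small in terms of these. Then there are distinct numbers $c_j$, with $c^-<c^+$ at each thick point, such that (D3) holds for every choice of signs with $C_j\subset K_{\epsilon_j}$.*

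*Proof.* Consider only pairs lying in $K_+$ or in $K_-$, and call $x(y')-x(y)$ the *gap*. By compactness and visibility, pairs whose gaps tend to zero accumulate only at thick points. Fix disjoint small neighborhoods $U$ of the thick points. Choose $\eta>0$ so that every pair with gap at most $4\eta$ lies in one $U$.

At a thick point $y_0$, take $C^\pm\subset U$ so small that $|x-x(y_0)|<\eta/2$ on them, and put $c^\pm=x(y_0)\pm\eta$. Pairs whose members both lie in the other cells have gap at least some $\eta'\in(0,\eta]$, which does not depend on how the rest of $N$ is cut. Let $x$ vary by less than $\eta'/2$ on each other cell, and let its number be a value of $x$ on it.

Every number is within $2\eta$ of the values of $x$ on its cell. This settles pairs with gap greater than $4\eta$. Pairs in two of the other cells are settled by the choice of $\eta'$.

Any remaining pair lies in some $U$, with its first member in $C^-$ or its second in $C^+$. In the first case $c^-<x(y)-\eta/2$, while the number of the second cell exceeds $x(y')-\eta/2$. The second case is symmetric. Finally, perturb the numbers to make them distinct. ∎

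Call the arcs of a division that do not lie in $\partial N$ its *edges*. A division of a generic $f$ is *simple* if $d\le2$, its arcs meet at nonzero angles, and exactly one edge ends at each thick cusp. Such a division is split. The condition $d\le 2$ allows three cells at an interior point of $N$, two at a fold point, and one at a thin cusp.

Simple divisions exist. Choose $K_\pm$ whose relative interiors cover $N$, and apply Lemma 9 to a fine trivalent cell decomposition.

**Lemma 10.** *Any two simple divisions $\mathcal C,\mathcal C'$ of $f$ satisfy $[\mathcal C]\sim[\mathcal C']$.*

*Proof.* **Cutting a cell.** Suppose one simple division is obtained from another by cutting a cell $C$ along a chord, with one part keeping the old label and the other part $C''$ receiving a new one.

Slide the chord across $C''$ until $C''$ shrinks to a point of $\partial C$ that is neither a vertex nor a cusp. The part with the old label stays inside $C$, and the other part stays inside $C''$. No pair has both members in $C$. So (D2) and (D3) hold throughout.

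The chord raises $d$ by one at each of its ends. Thus $d\le3$, and the value $3$ occurs only when an end passes a vertex or a cusp. Just before $C''$ disappears, its two corners are the only nearby points with $d=2$. By Lemmas 6 and 7, the two classes differ by a stabilization.

A new label is always available: keep the sign and change the number slightly.

**Changing labels.** Suppose two simple divisions differ only in the label of one cell. Cut that cell and give its two parts the two labels. The result is obtained from each division by cutting, so their classes are $\sim$-equivalent.

For fixed cells and signs, (D3) defines an open convex set of vectors $(c_j)$. Any two of its points giving distinct labels are joined by changes of one coordinate at a time, keeping the labels distinct. So the $\sim$-class does not depend on the numbers $c_j$.

**Common refinement.** By Lemmas 6 and 8, we may assume that the edges of $\mathcal C$ and $\mathcal C'$ share an initial arc at each thick cusp and are otherwise in general position. Let $K_\pm$ be the union of the cells of sign $\pm1$ in either division.

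Superimpose the two graphs, and add edges to obtain a decomposition $\mathcal O$ into disks to which Lemma 9 applies. We can do this so that the only points with $d=3$ are crossings of an edge of $\mathcal C$ with an edge of $\mathcal C'$, and $d\le2$ elsewhere. Give $\mathcal O$ the numbers from Lemma 9. Each cell of $\mathcal O$ inherits one sign from $\mathcal C$ and one from $\mathcal C'$, and any choice between these gives a division.

At each crossing, displace one half of the $\mathcal C'$-edge slightly along the $\mathcal C$-edge. This gives a simple refinement $\mathcal O_1$ of $\mathcal C$. Exchanging the roles gives a simple refinement $\mathcal O_2$ of $\mathcal C'$. By Lemma 8, all the labellings just described remain valid along the deformation from $\mathcal O_1$ through $\mathcal O$ to $\mathcal O_2$.

A decomposition of a disk into closed disks is obtained by successively cutting along chords: take an ear decomposition of its 2-connected graph, starting from the boundary. So $\mathcal C$ is equivalent to $\mathcal O_1$ with the signs from $\mathcal C$. Change these one at a time to the signs from $\mathcal C'$. Pass to $\mathcal O_2$ by Lemma 6. Finally, $\mathcal O_2$ with these signs is equivalent to $\mathcal C'$ in the same way. ∎

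*Proof of Lemma 3.* Define $\Phi(f)$ to be the $\sim$-class of $[\mathcal C]$ for any simple division $\mathcal C$. This is well defined by Lemma 10.

(a) In the standard position, use the $m$ disks of $N$ as cells, with sign $+1$ and numbers in the order of their $x$-coordinates. The divisor $G$ agrees with $B$ over $D_2^2$ and has no multiple points elsewhere. So its braid system is that of $B$.

(b) Fix $t_0$. It suffices to show that $\Phi(f_t)$ is constant for $t$ near $t_0$, excluding $t_0$ if it is an event time. Cut $N$ at time $t_0$ into small cells, and extend the cutting to nearby times as follows.

- Near each thick point, cut along $s=s_0$.
- Near a thin beaks point, cut along $w=0$.
- Near a thin lips point, let the small component of $N$ be one cell.
- Elsewhere, use a trivalent decomposition with no vertex at a thin cusp, and carry it by an isotopy of $F$ that follows $\partial N$ and its cusps.

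Lemma 9 provides labels at $t_0$, and Lemma 8 shows that they remain valid nearby. By (2.1) the resulting divisions are simple at all nearby times other than an event time. At the event itself we have:

| event | local degree | cells | $d$ |
|---|---|---|---|
| thick lips or beaks | $-1$ | 2 | 1 |
| swallowtail | $0$ | 2 | 2 |
| thin beaks | $1$ | 2 | 3 |
| thin lips | $1$ | 1 | 2 |

If there is no event, or the event is of one of the first three kinds, all cells remain disks and Lemma 6 applies. At a thin lips point one cell is born or dies. The only nearby points with $d=2$ on the side where this cell is a disk are its two thin cusps, so Lemma 7 applies, with time reversed if necessary. In every case the $\sim$-class is unchanged. ∎

## References

[A] J. W. Alexander, *A lemma on systems of knotted curves*, Proc. Nat. Acad. Sci. U.S.A. **9** (1923), 93–95.

[B] J. Birman, *Braids, links, and mapping class groups*, Ann. of Math. Stud., vol. 82, Princeton Univ. Press, 1974.

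[Gr] M. Gromov, *Partial differential relations*, Springer, 1986.

[K1] S. Kamada, *Alexander's and Markov's theorems in dimension four*, Bull. Amer. Math. Soc. (N.S.) **31** (1994), 64–67.

[K2] S. Kamada, *Braid and knot theory in dimension four*, Math. Surveys Monogr., vol. 95, Amer. Math. Soc., 2002.

[K3] S. Kamada, *A characterization of groups of closed orientable surfaces in 4-space*, Topology **33** (1994), 113–122.

[Ko] S. Kolay, *Piecewise linear generalized Alexander's theorem in dimension at most 5*, arXiv:1703.08588.

[LR] S. Lambropoulou and C. P. Rourke, *Markov's theorem in 3-manifolds*, Topology Appl. **78** (1997), 95–122.

[Ma] T. Matumoto, *On the smooth unknotting conjecture in dimension four*, RIMS Kôkyûroku **1766** (2011).

[Mo] H. R. Morton, *Threading knot diagrams*, Math. Proc. Cambridge Philos. Soc. **99** (1986), 247–260.

[R] L. Rudolph, *Braided surfaces and Seifert ribbons for closed braids*, Comment. Math. Helv. **58** (1983), 1–37.

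[Ri] J. H. Rieger, *Families of maps from the plane to the plane*, J. London Math. Soc. (2) **36** (1987), 351–369.

[RS1] C. P. Rourke and B. J. Sanderson, *Introduction to piecewise-linear topology*, Springer, 1972.

[RS2] C. P. Rourke and B. J. Sanderson, *The compression theorem I*, Geom. Topol. **5** (2001), 399–429.

[SY] A. Shimizu and Y. Yaguchi, *Crossing matrix and a polynomial invariant of braid systems up to Hurwitz equivalence*, arXiv:2601.02323.
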